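\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\La}{\mathfrak{L}}
\newcommand{\Iw}{\mathfrak{a}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\Proj}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\oM}{\overline{\mathbb{M}}}
\newcommand{\bi}{\bar{\imath}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
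\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\title{Macdonald complexes and the strong norm formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khoroshkin attached to each dominant weight a complex of modules over the current
superalgebra $\g\otimes\C[x,\xi]$ whose Euler characteristic is a dual Macdonald
polynomial. His construction uses a total order on weights, and the Ext pairing of a
complex with itself was left uncomputed.

For every semisimple $\g$ we prove his conjecture that the complexes depend only on the
dominance order, and we compute their derived endomorphism algebras. These algebras are
formal and free supercommutative. The degrees of their generators are given by the
exponents of ideals in the poset of positive coroots. Taking Euler characteristics gives
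Macdonald's norm formula. The case of weight zero, which the proof uses, is the strong
Macdonald theorem of Fishel, Grojnowski and Teleman.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Fix a complex semisimple Lie algebra $\g$ of rank $r$, with Cartan subalgebra $\h$, roots
$\Phi\supset\Phi_+$, Weyl group $W$, weight lattice $\PP$ and dominant weights $\PP_+$.
Write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive roots. Two facts are basic for
the Macdonald polynomials $P_\lambda(q,t)$. The first is their existence: orthogonalizing
the orbit sums gives the same result for all total orders refining $\le$. The second is the
product formula for $\langle P_\lambda,P_\lambda\rangle$, conjectured by Macdonald and
proved by Cherednik~\cite{Ch1}. We lift both facts to modules over the Lie superalgebra
$\La=\g\otimes\C[x,\xi]$, where $x$ is even and $\xi$ is odd.

Let $\calI$ be the category of bigraded $\La$-modules with finite-dimensional components
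and degrees bounded below. Let $\calD^-$ be the derived category of bounded above complexes
whose total space has the same two properties. Up to shifts, the simple modules are the
irreducible $\g$-modules $L(\lambda)$; let $\Proj(\lambda)$ be their projective covers.
Write $N^\vee$ for the graded dual of $N$, twisted by the Cartan anti-involution. The
graded Euler characteristic of $\Ext(M,N^\vee)$ is the Macdonald pairing of the characters
of $M$ and $N$, see~\cite{Kh}; this fixes our normalization of the pairing.

For $S\subset\PP_+$ let $\calD^-_S$ consist of the complexes whose cohomology involves only
the $L(\mu)$ with $\mu\in S$, and let $\bi^!_S$ be left adjoint to its inclusion in
$\calD^-$. The main theorem of~\cite{Kh} fixes a total order refining $\le$ and takes for
$S$ the initial segment ending at $\lambda$. It says that the complexes
$\bi_S^!\Proj(\lambda)$ are pairwise Ext-orthogonal, and it expresses the pairing of
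$\bi_S^!\Proj(\lambda)$ with itself through the weight $\lambda$ part of its cohomology.
Two questions remain: whether the total order matters, and what this weight space is.

Using the dominance order only, define the \emph{standard} and \emph{proper standard}
complexes
\[
\M(\lambda)=\bi^!_{\le\lambda}\Proj(\lambda),\qquad
\oM(\lambda)=\cone\bigl(L(\lambda)\to\bi^!_{<\lambda}L(\lambda)\bigr)[-1].
\]
Part (2) of our first theorem contains the conjecture stated in~\cite[\S5]{Kh}.

\begin{theorem}[Section~\ref{sec:order}]\label{thm:order}
Let $\lambda\in\PP_+$.
\begin{enumerate}
\item[(1)] The minimal projective resolutions of $\M(\lambda)$ and $\oM(\lambda)$ involve
only shifts of $\Proj(\mu)$ with $\mu\ge\lambda$.
\item[(2)] If $S$ contains all $\mu\le\lambda$ and no $\mu>\lambda$, then
$\bi^!_S\Proj(\lambda)\simeq\M(\lambda)$.
\item[(3)] For $\mu\neq\lambda$ we have
$\Ext(\M(\lambda),\M(\mu)^\vee)=\Ext(\M(\lambda),\oM(\mu)^\vee)=0$, while
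$\Ext(\M(\lambda),\oM(\lambda)^\vee)=\C$. The character of $\oM(\lambda)$ is $P_\lambda$.
\end{enumerate}
\end{theorem}

The second question concerns the algebras
\[
\calA^\lambda=\Ext(\M(\lambda),\M(\lambda))=H^\bullet(\M(\lambda))^\lambda,\qquad
\calB^\lambda=\Ext_{\calI/\calI^{<\lambda}}(L(\lambda),L(\lambda)).
\]
Here Ext is summed over all shifts, and $\calI^{<\lambda}$ is the Serre subcategory of
modules built from the $L(\mu)$ with $\mu<\lambda$. For $k\ge0$ consider the lower ideal
\[
I_k=\{\beta^\vee:\ \beta\in\Phi_+,\ \langle\lambda,\beta^\vee\rangle\le k\}
\]
in the poset of positive coroots. Its \emph{exponents} $h_1(k),\dots,h_r(k)\ge0$, in the
sense of Sommers and Tymoczko~\cite[\S3]{ST}, are defined by
\[
\#\{i: h_i(k)\ge j\}=\#\{\beta^\vee\in I_k:\ \hgt\beta^\vee=j\}\qquad(j\ge1).
\]
The following is our main result.

\begin{theorem}[Section~\ref{sec:norm}]\label{thm:norm}
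For every $\lambda\in\PP_+$ the algebras $\calA^\lambda$ and $\calB^\lambda$ are free
supercommutative. Each has two generators for every pair $k\ge0$, $1\le i\le r$. With
$h=h_i(k)$, these are:
\begin{enumerate}
\item[(1)] for $\calB^\lambda$, two classes in $\Ext^{h+1}$, an even one of bidegree
$(k,h+1)$ and an odd one of bidegree $(k+1,h)$;
\item[(2)] for $\calA^\lambda$, two classes in $H^{-h}(\M(\lambda))$, an odd one of
bidegree $(k,h+1)$ and an even one of bidegree $(k+1,h)$.
\end{enumerate}
The two derived endomorphism dg algebras that compute $\calA^\lambda$ and $\calB^\lambda$
are formal.
\end{theorem}

The Euler characteristic of $\calB^\lambda=\Ext(\oM(\lambda),L(\lambda))$ is
$\langle P_\lambda,P_\lambda\rangle$, so we recover the norm formula.

\begin{corollary*}
$\displaystyle\langle P_\lambda,P_\lambda\rangle=
\prod_{k\ge0}\prod_{i=1}^r\frac{1-q^{k+1}t^{h_i(k)}}{1-q^{k}t^{h_i(k)+1}}.$
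\end{corollary*}

\noindent\textbf{A historical remark.}
For $\lambda=0$ one has $\calB^0=H^\bullet(\La,\g)$, and Theorem~\ref{thm:norm}(1) is the
strong Macdonald conjecture of Hanlon and Feigin. It was proved by Fishel, Grojnowski and
Teleman~\cite{FGT}, and extended to twisted and parahoric algebras by Slofstra~\cite{Sl}.
We use the theorem of~\cite{FGT} and do not reprove it. Without the odd variable, the
analogues of both our theorems follow from the BGG reciprocity of Chari and Ion~\cite{CI}
and the known structure of Weyl modules. Without the even variable, the closest analogue
of Theorem~\ref{thm:order} is Bezrukavnikov's quasi-exceptional set on the nilpotent
cone~\cite{Be}.

For $\La$ itself the closest work is that of Kato, Khoroshkin and Makedonskyi~\cite{KKM}.
Outside type $G_2$ they categorify the operators $T_i$ and $Y^\mu$ of the double affine
Hecke algebra, and for dominant weights they construct eigencomplexes whose characters are
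Macdonald polynomials. Our reflection functors are theirs. They also point out that bounds
on Ext groups should turn the eigenvalue property into orthogonality, which is the idea of
Lemma~\ref{lem:indep}. Their own vanishing conjecture concerns Ext groups without the
duality $\vee$, and we do not address it. We know of no earlier proof of
Theorem~\ref{thm:order}, or of Theorem~\ref{thm:norm} for $\lambda\ne0$.

Our wall-crossing is modelled on Cherednik's intertwiners~\cite{Ch2}. Moving a convex
window of weights is familiar from~\cite{HLS}, and changing a free module along one root
hyperplane at a time is familiar from~\cite{ABCHT}. The formality argument is a variant of
Manetti's formality transfer~\cite{Ma}.

\subsection{Outline of the paper}
Section~\ref{sec:frame} fixes the framework. In Section~\ref{sec:refl} we construct
reflection functors and prove Theorem~\ref{thm:order}.

Section~\ref{sec:wall} is the core of the paper. We take the self-extensions of a character
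of the Iwahori superalgebra modulo a growing ball of weights. This gives a chain of
algebras whose first term is known from~\cite{FGT} and whose limit is
$H^\bullet(\h[x,\xi],\h)$. An upper bound for the growth at each step turns out to add up
exactly to the difference between the two ends. This determines all the intermediate terms.

In Section~\ref{sec:norm} we return to $\La$ and prove Theorem~\ref{thm:norm}.
Section~\ref{sec:ex} gives examples.

\section{Framework}\label{sec:frame}

\subsection{Iwahori superalgebras and gradings}
An affine weight $\nu+k\delta$ is viewed as the function $\nu(\cdot)+k$ on
$\h_{\mathbb R}$. For an alcove $C\subset\h_{\mathbb R}$ let
$\Iw_C\subset\g\otimes\C[x^{\pm1},\xi]$ be spanned by $\h[x,\xi]$ and the spaces
$\g_\gamma\otimes x^n\C[\xi]$ with $\gamma+n\delta$ positive on $C$. For the fundamental
alcove $C_0$ we have $\Iw_{C_0}\subset\La$.

All modules are bigraded, have $\h$-weights in $\PP$, and have the parity of the
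$\xi$-degree. A vector of weight $\nu$ and $x$-degree $k$ has affine weight $\nu+k\delta$.
We allow rational $k$; this only replaces a category by a direct sum of copies of it. Let
$\calD(\La)$ and $\calD(C)$ be the bounded derived categories of finite-dimensional modules
over $\La$ and $\Iw_C$. The simple $\Iw_C$-modules are shifts of the characters $\C_\nu$,
$\nu\in\PP$.

A vector of $\xi$-degree $l$ in the $n$-th term of a complex has \emph{total degree} $n+l$.
Thus complexes are dg modules with $\xi$ in degree $1$, and all signs and parities refer to
the total degree. We write $q^kt^lM$ for $M$ with bidegrees raised by $(k,l)$ and total
degrees unchanged. A \emph{shift} of $M$ is an object $q^kt^lM[d]$. All our covariant
functors commute with shifts.

\subsection{Quotient categories}
Let $\calD$ be $\calD(\La)$ or $\calD(C)$, and let $S$ be a subset of $\PP_+$ or $\PP$
respectively. Let $\calD_S\subset\calD$ be generated by the shifts of the simples labelled
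by $S$. Put
\[
E_S(M,N)=\bigoplus_{d,k,l}\Hom_{\calD/\calD_S}(M,q^kt^lN[d]).
\]
The displayed summand has \emph{degree} $\eps^dq^kt^l$ and total degree $d$. For modules it
is the part of $\Ext^{d+l}$ of bidegree $(k,l)$. For such a graded space $E$ we write
$\ch E$ for its generating series in $\eps,q,t$, and $E_n$ for its part of $q$-degree $n$.
Note that $\ch E_S(uM,N)=u\ch E_S(M,N)$ for a monomial $u=q^kt^l$.

Our modules are the graded modules over an algebra $U=\bigoplus e_\nu Ue_{\nu'}$ whose
indecomposable projectives are the $Ue_\nu$. It is positively graded and locally finite:
use the degree $k+l$ for $\La$, and for $\Iw_C$ use $l$ plus the value of the affine weight
at a point of $C$. Hence an Ext group of given bidegree only involves finite-dimensional
truncations. Put $e=\sum_{\nu\notin S}e_\nu$. The Serre quotient functor is $M\mapsto eM$,
and $\calD/\calD_S$ is the derived category of the Serre quotient~\cite[Theorem 3.2]{Mi}.
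Therefore
\[
E_S(M,N)=\Ext_{eUe}(eM,eN).
\]
The bar resolution now shows:
\begin{equation}\label{eq:finite}
\text{$E_S(M,N)$ is finite-dimensional in each bidegree, and its bidegrees are bounded
below.}
\end{equation}
In the same notation the left adjoint on $\calD^-$ is
\begin{equation}\label{eq:adjoint}
\bi^!_SM=\cone\bigl(Ue\otimes^{L}_{eUe}eM\to M\bigr).
\end{equation}
Indeed, $e$ kills this cone, and the tensor product is left orthogonal to $\calD^-_S$.

Let $R=S(\h^*)=H^\bullet(\h[\xi],\h)$, with $\h^*$ in degree $t$. Through the projection
$\Iw_C\to\h[\xi]$ and the tensor product, $R$ acts centrally on $\calD(C)$ and its
quotients. By the bar resolution again, for $\nu\notin S$ the algebra $E_S(\C_\nu,\C_\nu)$
lives in $q$-degrees $\ge0$ and its part of $q$-degree zero is $R$. For a root $\beta$ put
\[
M/\beta=\cone(\beta:t^{-1}M\to M).
\]
Call a complex \emph{pure} if it has a single affine weight. It is then inflated from
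$\h[\xi]$. Every complex in $\calD(C)$ is filtered by its affine weight spaces; larger
values at a generic point of $C$ give subcomplexes.

\subsection{The strong Macdonald theorem}
Let $h_1,\dots,h_r$ be the exponents of $\g$, which are the exponents of the ideal of all
positive coroots. Put
\[
f_m(h)=\frac{1+\eps q^mt^h}{1-q^mt^{h+1}}.
\]

\begin{theorem}[{\cite[Theorems B and 1.13]{FGT}}]\label{thm:FGT}
The algebra $H^\bullet(\Iw_{C_0},\h)$ is a free supercommutative $R$-algebra with
generators of degrees $q^mt^{h_i+1}$ and $\eps q^mt^{h_i}$, where $m\ge1$ and
$1\le i\le r$. Its series is
\[
p_0=(1-t)^{-r}\prod_{m\ge1}\prod_{i=1}^rf_m(h_i).
\]
\end{theorem}

We shall also use the following restatement of the definition of exponents. If an ideal $I$
has exponents $h_i(I)$ and $f$ is a nowhere vanishing function, then
\begin{equation}\label{eq:telescope}
\prod_{i=1}^rf(h_i(I))=f(0)^r\prod_{\beta^\vee\in I}
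\frac{f(\hgt\beta^\vee)}{f(\hgt\beta^\vee-1)}.
\end{equation}

\section{Reflection functors and the dominance order}\label{sec:refl}

\subsection{Reflection functors}
Fix a $W$-invariant rational inner product on $\PP_{\mathbb R}$. Call
$\eta\in\PP_{\mathbb R}$ \emph{regular} if $\langle\eta,\gamma^\vee\rangle\notin\Z$ for all
roots $\gamma$. For regular $\eta$ let $\prec$ be the order on $\PP$ generated by
\[
\nu-j\gamma\prec\nu\qquad
(\gamma\in\Phi,\ j\in\Z,\ 0<j<\langle\nu-\eta,\gamma^\vee\rangle).
\]
It depends only on the connected component of $\eta$ in the regular set. The inequalities
on $j$ say exactly that $\nu-j\gamma$ is closer to $\eta$ than $\nu$ is. So the weights in
any ball centred at $\eta$ form a lower set.

\begin{lemma}\label{lem:refl}
Let $\eta$ be regular. Let $C,C'$ be adjacent alcoves, separated by an affine root
$\hat\gamma=\gamma+n\delta$ which is positive on $C$. There is an equivalence
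$\Psi:\calD(C)\to\calD(C')$ with the following property. Let $M$ be pure of affine weight
$\hat\nu=\nu+k\delta$, and put $\sigma=\langle\nu-\eta,\gamma^\vee\rangle$. As a complex of
$\h\xi$-modules, the weight space of $\Psi M$ of weight $\hat\nu-j\hat\gamma$ is
quasi-isomorphic to
\[
t^{-1}M\ \ (j=0<\sigma),\qquad M\ \ (j=0>\sigma),\qquad
(M/\gamma)[-1]\ \ (0<j<\sigma),\qquad M/\gamma\ \ (\sigma<j<0),
\]
and all other weight spaces are acyclic. Moreover, $\Psi(\calD_S)=\calD_S$ for every lower
set $S$.
\end{lemma}

\begin{proof}
This is the rank one construction of~\cite{KKM}; we give a proof valid in all types. After
conjugating by the tensor product with a character we may assume that
$-1<\langle\eta,\gamma^\vee\rangle<0$.

Let $\pi^*$ be the restriction from $\mathfrak p=\Iw_C+\Iw_{C'}$ to $\Iw_C$. The quotient
of the corresponding supergroups is $\mathbb P^1$ with structure sheaf $\Omega^\bullet$,
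and $\Iw_C,\Iw_{C'}$ are the stabilizers of $0,\infty$. The right adjoint $\pi_*M$ is the
cohomology of the homogeneous bundle with fibre $M$ at $0$. The left adjoint is
$\pi_!M=(\pi_*M^*)^*$. Let $\dot s$ be the twist by a representative of the reflection $s$
in $\hat\gamma$, and put
\[
T=\cone(\pi^*\pi_*\to\mathrm{Id})[-1],\qquad \Psi=\dot s\circ T.
\]
Thus $\Psi M$ is the cohomology of the sheaf of sections that vanish at $\infty$.

Let $m=\langle\nu,\gamma^\vee\rangle$. The sections over $\mathbb P^1\setminus\{\infty\}$
form $\C[y,dy]\otimes M$. Here $y$ has weight $\hat\gamma$, and $H\xi\in\h\xi$ acts on
forms by contraction with $\pm\gamma(H)y\partial_y$. So
$\Lambda=\langle1,dy/y\rangle$ is the module $\C/\gamma$. The sections over
$\mathbb P^1\setminus\{0,\infty\}$ form $\bigoplus_{i\in\Z}y^i\Lambda\otimes M$, and those
that vanish at $0$ fill the weight spaces $\hat\nu+i\hat\gamma$ with $i\ge1$. By symmetry,
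those that vanish at $\infty$ fill the weight spaces $s\hat\nu-i\hat\gamma$ with $i\ge1$.
Hence the \v Cech complex reduces to
\[
\C[y,dy]\otimes M\longrightarrow\bigoplus_{i\ge-m}y^i\Lambda\otimes M.
\]
This gives the stated weight spaces.

The left adjoint of $T$ is $T'=\cone(\mathrm{Id}\to\pi^*\pi_!)$, see~\cite{AL}, and
$T'M=(TM^*)^*$. For $m=0$ and $m=-1$ the computation gives $T'T\C_\nu\simeq\C_\nu$. The
counit $T'T\C_\nu\to\C_\nu$ is nonzero, so it is invertible. Thus $T$ is bijective on
morphisms out of these $\C_\nu$. By the projection formula
$T(M\otimes\pi^*V)\simeq TM\otimes\pi^*V$, it is also bijective on morphisms out of
$\C_\nu\otimes\pi^*V$ for all $\mathfrak p$-modules $V$. These objects generate $\calD(C)$,
so $\Psi$ is fully faithful. Induction along $\prec$ shows that $\Psi(\calD_S)$ contains
all simples labelled by a lower set $S$. Taking $S=\PP$ shows that $\Psi$ is an
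equivalence.
\end{proof}

Since $T\C\simeq t^{-1}\C$, the projection formula also gives an isomorphism of functors
\begin{equation}\label{eq:Tres}
T\pi^*\simeq t^{-1}\pi^*.
\end{equation}

An element $g$ of the extended affine Weyl group $W\ltimes\PP^\vee$ lifts to an
automorphism of $\g\otimes\C[x^{\pm1},\xi]$ which carries $\Iw_{C_0}$ to $\Iw_{gC_0}$.
Pullback gives an equivalence $g^*:\calD(gC_0)\to\calD(C_0)$ that acts on affine weights by
$\hat\nu\mapsto\hat\nu\circ g$. Choose a minimal gallery from $C_0$ to $gC_0$, and let
$\Psi_g$ be the composite of the functors $\Psi$ along it, followed by $g^*$. We never
compare different galleries, so no braid relations are needed. From now on the alcove is
$C_0$.

\begin{lemma}\label{lem:indep}
Let $S\subset S'$ be finite lower sets that contain all predecessors of $\nu$ but not
$\nu$. Then $E_S(\C_\nu,M)\to E_{S'}(\C_\nu,M)$ is bijective for all $M$.
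\end{lemma}

\begin{proof}
We may assume $S'=S\sqcup\{\nu'\}$. It then suffices to prove that
$E=E_S(\C_\nu,\C_{\nu'})$ vanishes. Let $g$ be the translation by a coweight $\omega$ with
$\nu(\omega)\ne\nu'(\omega)$. The functor $\Psi_g$ induces an autoequivalence of
$\calD/\calD_S$. All predecessors of $\nu$ and $\nu'$ lie in $S$. So, up to powers of $t$,
this autoequivalence multiplies $\C_\nu$ by $q^{\nu(\omega)}$ and $\C_{\nu'}$ by
$q^{\nu'(\omega)}$. Hence $E$ has a linear automorphism of nonzero $q$-degree.
By~\eqref{eq:finite}, $E=0$.
\end{proof}

\subsection{Independence of the total order}\label{sec:order}
Take $\eta$ in the component
\begin{equation}\label{eq:cell}
-1<\langle\eta,\gamma^\vee\rangle<0\qquad(\gamma\in\Phi_+).
\end{equation}
Then the weights of any finite-dimensional $\g$-module form a lower set. Fix
$\lambda\in\PP_+$ and put $S_\lambda=W\cdot\{\mu\in\PP_+:\mu<\lambda\}$. The antidominant
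weight $\lambda_-\in W\lambda$ is the point of its orbit closest to $\eta$, so all its
predecessors lie in $S_\lambda$. Let $\ell$ be the number of positive roots not orthogonal
to $\lambda$, and let $W_\lambda(t)$ be the Poincar\'e polynomial of the stabilizer of
$\lambda$.

\begin{lemma}\label{lem:ind}
Naturally in $M\in\calD(\La)/\calD_{<\lambda}$, the space $E_{S_\lambda}(\C_{\lambda_-},M)$
is a direct sum of shifted copies of $E_{<\lambda}(L(\lambda),M)$. The shifts have
generating function $t^\ell W_\lambda(t)$.
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:refl}, restriction from $\La$ to $\Iw_{C_0}$ has a left adjoint
$\pi_!$. The complex $\pi_!\C_\nu$ is inflated from $\g[\xi]$. It is dual to the cohomology
of the flag variety with coefficients in $\Omega^\bullet$, twisted by the line bundle with
fibre $\C_{-\nu}$. Filter $\Omega^\bullet$ by line bundles and apply the Borel--Weil--Bott
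theorem. The possible constituents of $\pi_!\C_\nu$ have highest weights
\[
w\nu+w\Bigl(\rho-\sum_{\gamma\in\Gamma}\gamma\Bigr)-\rho\qquad
(w\in W,\ \Gamma\subset\Phi_+),
\]
with $\xi$-degree $|\Gamma|$ and total degree $|\Gamma|-\ell(w)$. The expression in
brackets is a weight of $L(\rho)$. So these highest weights are at most the dominant
conjugate $\nu_+$ of $\nu$. Equality holds exactly when $w\nu=\nu_+$ and $\Gamma$ is the
inversion set of $w$. All these copies of $L(\nu_+)$ have total degree zero, so none of
them cancel.

Consequently $\pi_!$ maps $\calD_{S_\lambda}$ to $\calD_{<\lambda}$, and the adjunction
descends to the quotients. Let $K=\pi_!\C_{\lambda_-}$, graded by total degree. Split the
bigraded $\g$-module $K^0$ as $\operatorname{im}\partial\oplus H\oplus K'$, where
$\operatorname{im}\partial\oplus H=\ker\partial$. Since $\g\xi$ raises the total degree,
$K'\oplus K^{>0}\subset H\oplus K'\oplus K^{>0}$ are dg submodules of $K$. The first, and
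the quotient of $K$ by the second, lie in $\calD_{<\lambda}$. So in the quotient category
\[
K\simeq H\simeq\bigoplus_{w\lambda_-=\lambda}t^{\ell(w)}L(\lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $\mu\not\ge\lambda$ be dominant, and let $S'$ be the union of $S_\lambda$ with the set
of weights of $L(\mu)$. This lower set does not contain $\lambda_-$. By
Lemma~\ref{lem:indep},
$E_{S_\lambda}(\C_{\lambda_-},L(\mu))=E_{S'}(\C_{\lambda_-},L(\mu))=0$. Lemma~\ref{lem:ind}
gives
\begin{equation}\label{eq:vanish}
E_{<\lambda}(L(\lambda),L(\mu))=0\qquad(\mu\not\ge\lambda).
\end{equation}

Let $M$ be $\M(\lambda)$ or $\oM(\lambda)$, and let $e=\sum_{\nu\not<\lambda}e_\nu$. The
complex $M$ is left orthogonal to $\calD^-_{<\lambda}$. So by~\eqref{eq:adjoint} we have
$\Ext(M,L(\mu))=\Ext_{eUe}(eM,eL(\mu))$. Filter $eM$ by the degree $k+l$. The graded pieces
are quasi-isomorphic to finite sums of shifts of $eL(\lambda)$, and only finitely many of
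them contribute to a given bidegree. Hence~\eqref{eq:vanish} implies (1).

We have $\Ext(\M(\lambda),L(\lambda))=\Ext(\Proj(\lambda),L(\lambda))=\C$. So the cone of
$\Proj(\lambda)\to\M(\lambda)$ is a complex of shifts of $\Proj(\mu)$ with $\mu>\lambda$.
It is left orthogonal to $\calD^-_S$, while $\M(\lambda)\in\calD_S^-$. This proves (2).

If $\mu\not\ge\lambda$, the vanishing in (3) follows from (1). If $\mu>\lambda$, it follows
from (1) and the symmetry $\Ext(M,N^\vee)\simeq\Ext(N,M^\vee)$. Finally, the cohomology of
$\oM(\lambda)$ contains $L(\lambda)$ once, and otherwise only $L(\mu)$ with $\mu<\lambda$.
This gives the diagonal Ext group. The character of $\oM(\lambda)$ is orthogonal to those
of the $L(\mu)$ with $\mu<\lambda$, so it equals $P_\lambda$.
\end{proof}

\section{Wall-crossing for the Iwahori superalgebra}\label{sec:wall}

\subsection{A single wall}
Call $v\in\PP_{\mathbb R}$ \emph{generic} if it is orthogonal to no nonzero weight. Put
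$\Phi_v=\{\gamma\in\Phi:(\gamma,v)>0\}$, and let $\rho_v$ be the half-sum of $\Phi_v$. For
$\mu\in\PP$ consider the sphere through $\mu$ centred at $\eta=\mu-v$. A weight
$\mu-\kappa\neq\mu$ lies on it if and only if $2(\kappa,v)/(\kappa,\kappa)=1$. For generic
$v$ there is at most one such $\kappa$.

A \emph{wall} is a triple $(\mu,v,\beta)$ with $v$ generic, $\beta\in\Phi$, and
$m=\langle v,\beta^\vee\rangle$ a positive integer. The weights on the sphere are then
$\mu$ and $\mu'=\mu-m\beta$, and $\pm\beta$ are the only roots $\gamma$ with
$\langle\eta,\gamma^\vee\rangle\in\Z$. Let $S$ be the set of weights strictly inside the
sphere, and put
\[
b=\C_\mu,\qquad u=q^mt^{\langle\rho_v,\beta^\vee\rangle}.
\]
We call the wall \emph{simple} if $\beta$ is a simple root and
$\langle\eta,\beta^\vee\rangle=0$.

\begin{proposition}\label{prop:wall}
There are a shift $a$ of $\C_{\mu'}$ and autoequivalences $Y,Y'$ of $\calD/\calD_S$ with
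\[
Ya\simeq ua,\qquad Y(a/\beta)\simeq u\,a/\beta,\qquad Y'b\simeq ub,
\]
and with exact triangles
\[
Yb\to b\to u\,a/\beta,\qquad Y'a\to a\to t\,b/\beta.
\]
For a simple wall we may take $a=\C_{\mu'}$. The functor $T$ attached to $\beta$ then
induces an autoequivalence of $\calD/\calD_S$ with $Ta\simeq b$ and
$TY^{-1}b\simeq t^{-1}a$.
\end{proposition}

\begin{proof}
Use the functors $\Psi$ attached to a regular point $\eta'$ close to $\eta$ with
$\langle\eta'-\eta,\beta^\vee\rangle<0$. The sets $S$, $S\cup\{\mu'\}$ and
$S\cup\{\mu',\mu\}$ are cut out by balls centred at $\eta'$, so they are lower sets. By
Lemma~\ref{lem:refl}, a functor $\Psi$ with $\gamma\ne\pm\beta$ sends a pure complex of
weight $\mu$ or $\mu'$ to a shift of itself modulo $\calD_S$.

This reduces the proposition to simple walls. First tensor with a character to make
$\langle\eta,\beta^\vee\rangle=0$. Then choose $g$ such that the linear part of $g^{-1}$
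takes $\beta$ to a simple root and $gC_0$ lies in the same strip $n<\beta<n+1$ as $C_0$.
The functor $\Psi_g$ involves only roots $\gamma\neq\pm\beta$, and it transports the
statement from a simple wall with the same $u$.

So let the wall be simple, and let $s=s_\beta$. Then $sS=S$ and $s\mu=\mu'$. In
$\calD/\calD_S$, Lemma~\ref{lem:refl} gives $Ta\simeq b$, $T(a/\beta)\simeq b/\beta$ and a
triangle
\begin{equation}\label{eq:Tb}
(b/\beta)[-1]\to Tb\to t^{-1}a.
\end{equation}
Choose a coweight $\omega$ with $\beta(\omega)=1$. Put $g(o)=so+\omega$ for
$o\in\h_{\mathbb R}$, and let $\Pi=\Psi_g$. Since $g$ preserves the strip $0<\beta<1$,
there are monomials $u_a,u_b$ with
\[
\Pi a\simeq u_ab,\qquad \Pi b\simeq u_ba,\qquad \Pi(a/\beta)\simeq u_a\,b/\beta,\qquad
\Pi(b/\beta)\simeq u_b\,a/\beta.
\]

We claim that $u_b/u_a=u/t$. The exponent of $q$ is $(\mu-\mu')(\omega)=m$. Let $n_\gamma$
be the number of steps of the gallery whose affine root $\hat\gamma$ has linear part
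$\gamma$. The exponents of $t$ in $u_b$ and $u_a$ are $-\sum_{\Phi_v}n_\gamma$ and
$-\sum_{s\Phi_v}n_\gamma$. We have $n_{\pm\beta}=0$. For $\gamma\ne\pm\beta$ the roots
$\gamma$ and $s\gamma$ have the same sign, so for $o\in C_0$
\[
n_\gamma-n_{-\gamma}=\lfloor\gamma(o)\rfloor-\lfloor\gamma(go)\rfloor=-\gamma(\omega).
\]
Hence the exponent of $t$ in $u_b/u_a$ is
\[
\tfrac12(2\rho_v-\beta)(\omega)-\tfrac12(2s\rho_v+\beta)(\omega)
=\langle\rho_v,\beta^\vee\rangle-1,
\]
as claimed.

Put $Y=tu_a^{-1}\Pi T$ and $Y'=\Pi Y\Pi^{-1}$. The stated isomorphisms follow at once.
Applying $tu_a^{-1}\Pi$ to~\eqref{eq:Tb} gives the first triangle. Applying $u_b^{-1}\Pi$
to the first triangle gives the second.
\end{proof}

Put $b_k=Y^kb$ for $k\in\Z$. We obtain triangles
\[
u^k(a/\beta)[-1]\xrightarrow{\ i_k\ }b_k\xrightarrow{\ z_k\ }b_{k-1},\qquad
z_{k+1}=Y(z_k).
\]
Since $\ch E_S(b_k,a)=u^k\ch E_S(b,a)$, every given degree of $E_S(b_k,a)$ vanishes for
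large $k$. So the maps $b_k\to b$, $k\ge0$, are cofinal among the maps to $b$ whose cone is
built from shifts of $a$. Therefore
\begin{equation}\label{eq:colim}
E_{S\cup\{\mu'\}}(b,M)=\varinjlim_kE_S(b_k,M).
\end{equation}
We use the notation
\[
B=E_S(b,b),\quad B'=E_{S\cup\{\mu'\}}(b,b),\quad N=E_S(a,b),
\]
\[
F_k=E_S(b_k,b),\quad G_k=E_S\bigl(u^k(a/\beta)[-1],b\bigr).
\]
Thus $F_0=B$ and $\varinjlim F_k=B'$. There are long exact sequences of left $B$-modules
\begin{gather}
\cdots\to F_{k-1}\to F_k\to G_k\to\cdots\qquad(k\ge1),\label{eq:F}\\
\cdots\to E_S(t\,b/\beta,b)\to N\to E_S(Y'a,b)\xrightarrow{\ \partial\ }
E_S(t\,b/\beta,b)\to\cdots.\label{eq:N}
\end{gather}
Here $\ch E_S(Y'a,b)=u\ch N$. In any $q$-degree in which $\beta$ acts injectively on $B$,
the module $E_S(t\,b/\beta,b)$ equals $B/\beta B$, with the generator placed in degree
$\eps$.

By~\eqref{eq:finite} and~\eqref{eq:N}, $N$ lives in $q$-degrees $\ge0$, and
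$N_0=(R/\beta)c$ for a class $c$ of degree $\eps$. Put
\[
\theta=\partial(Y'c).
\]
The image of $\partial$ in $q$-degree $m$ is $R\theta$. If $\beta$ is injective on $B_m$,
then $\theta$ is an element of $B/\beta B$ of degree $\eps u$.

Up to shifts, $G_k$ is an extension of the kernel of $\beta:N\to N$ by its cokernel. So
$G_k$ is killed by $\beta^2$ and lives in $q$-degrees $\ge km$. Its part of $q$-degree $km$
is $R/\beta\oplus R/\beta$, with generators of degrees $u^k$ and $\eps u^k/t$. In
particular $\beta i_0=0$, so there is a morphism
\begin{equation}\label{eq:zprime}
z'\in E_S(b_{-1},b)\ \text{ of degree $t$ with }\ z'z_0=\beta.
\end{equation}

\subsection{Crossing all the walls on a ray}
Fix $\mu\in\PP$ and a generic $v$. For $\tau>0$ let $S_\tau$ be the set of weights strictly
inside the sphere through $\mu$ centred at $\mu-\tau v$. As $\tau$ grows, $S_\tau$
increases, one weight at a time, from $\varnothing$ to
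$S_\infty=\{\nu:(\nu-\mu,v)<0\}$. If the centre is regular at the moment when a weight is
added, then $E_{S_\tau}(b,b)$ does not change, by Lemma~\ref{lem:indep}.

The remaining moments are walls. Number them $j=1,2,\dots$, with data $\beta_j$, $m_j$,
$u_j$, $\theta_j$. Every pair $(\beta,m)\in\Phi_v\times\Z_{>0}$ occurs exactly once, and
pairs with the same $\beta$ occur in the order of increasing $m$. We obtain a chain of
$R$-algebras
\[
H^\bullet(\Iw_{C_0},\h)=B(0)\to B(1)\to B(2)\to\cdots,\qquad
B(\infty)=\varinjlim B(j)=E_{S_\infty}(b,b),
\]
in which $B(j-1)\to B(j)$ is the map $B\to B'$ of the $j$-th wall.

\begin{lemma}\label{lem:infty}
The derived endomorphism algebra of $b$ in $\calD/\calD_{S_\infty}$ is quasi-isomorphic to
the Chevalley--Eilenberg algebra $C^\bullet(\h[x,\xi],\h)$, whose differential is zero. So
$B(\infty)$ is a free supercommutative $R$-algebra with series
$p_\infty=(1-t)^{-r}\prod_{m\ge1}f_m(0)^r$.
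\end{lemma}

\begin{proof}
Let $\mathfrak q\subset\Iw=\Iw_{C_0}$ be the sum of the $\h$-weight spaces with weights in
$\Phi_v\cup\{0\}$, and let $e=\sum_{\nu\notin S_\infty}e_\nu$. The exact functor
$K\mapsto e\operatorname{Ind}_{\mathfrak q}^{\Iw}K$ on $\h[x,\xi]$-modules of weight $\mu$
sends $\C_\mu$ to $eb$. The relative Chevalley--Eilenberg resolution of
$\operatorname{Ind}_{\mathfrak q}^{\Iw}\C_\mu$ consists of projectives $Ue_\nu$ with
$\nu\notin S_\infty$. Hence
\[
\RHom_{eUe}(eb,eb)=\RHom_{\Iw}(\operatorname{Ind}_{\mathfrak q}^{\Iw}\C_\mu,b)
=C^\bullet(\mathfrak q,\h)=C^\bullet(\h[x,\xi],\h).
\]
So our exact functor induces a quasi-isomorphism of derived endomorphism algebras.
\end{proof}

Starting from the series $p_0$ of Theorem~\ref{thm:FGT}, define
\begin{equation}\label{eq:pj}
p_j=p_{j-1}\cdot\frac{1-tu_j}{1-u_j}\cdot\frac{1+\eps u_j/t}{1+\eps u_j}.
\end{equation}
For $u_j=q^mt^h$ the ratio $p_j/p_{j-1}$ is $f_m(h-1)/f_m(h)$. So~\eqref{eq:telescope}
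shows that $p_j$ tends to $p_\infty$.

\begin{theorem}\label{thm:Iwahori}
Each $B(j)$ is a free supercommutative $R$-algebra with series $p_j$. At each wall the
sequences $0\to F_{k-1}\to F_k\to G_k\to0$, $k\ge1$, are exact. In particular all the maps
$B(j-1)\to B(j)$ are injective.
\end{theorem}

The degrees of the generators of a free supercommutative algebra are read off from the
unique product expansion of its series. So in each positive $q$-degree $B(j)$ has $r$
generators of total degree $0$ and $r$ generators of total degree $1$.

\begin{proof}
We prove the following statements by induction on $n$, for all $j$ at once.
\begin{enumerate}
\item[(a)] Modulo $q$-degrees $\ge n$, $B(j)$ is a free supercommutative $R$-algebra with
series $p_j$.
\item[(b)] The sequences~\eqref{eq:F} are short exact in $q$-degrees $<n$.
\item[(c)] If $m_j<n$, then $\theta_j$ is the residue modulo $\beta_j$ of a member of a
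system of free generators of $B(j-1)$.
\end{enumerate}
The case $n=1$ is clear. Assume (a)--(c) for $n$. Only the finitely many walls with
$m_j\le n$ affect $q$-degrees $\le n$. When one wall is under discussion we drop the index
$j$.

\smallskip
\emph{Step 1: the module $N$.} Put $\bar B=B/(\beta,\theta)$ if $m<n$, and
$\bar B=B/\beta B$ otherwise. By (a) and (c),
\[
\ch\bar B\equiv p_{j-1}\frac{1-t}{1+\eps u}\pmod{q^n}.
\]
We claim that $N=Bc\simeq\bar B$ in $q$-degrees $k<n$. For $k<m$ this is immediate
from~\eqref{eq:N}. Let $m\le k<n$, and assume the claim in degree $k-m$. The image of
$\partial$ contains $B\theta$. Since $\theta$ is an odd free generator, $B\theta$ is a
shifted copy of $\bar B$. So in $q$-degree $k$ it has the same graded dimension as the
source of $\partial$. Hence in this degree $\partial$ is injective with image $B\theta$,
and the claim follows from~\eqref{eq:N}.

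\smallskip
\emph{Step 2: no cancellation.} By Step 1, $\beta$ kills $N$ in $q$-degrees $<n$. Since
$m\ge1$, we get $\ch G_k\equiv u^k(1+\eps/t)\ch\bar B$ modulo $q^{n+1}$ for $k\ge1$.
Summing over $k$ and using~\eqref{eq:pj},
\[
\sum_{k\ge1}\ch G_k\equiv p_{j-1}\frac{u(1-t)(1+\eps/t)}{(1-u)(1+\eps u)}
=p_j-p_{j-1}\pmod{q^{n+1}}.
\]
The sequence~\eqref{eq:F} gives $\ch F_k\le\ch F_{k-1}+\ch G_k$ coefficientwise. Equality
holds in a given $q$-degree exactly when the sequence is short exact there. Add these
inequalities over all $k$ and all walls. Modulo $q^{n+1}$ the result is
\[
\ch B(\infty)\le\ch B(0)+\sum_j(p_j-p_{j-1}).
\]
By Theorem~\ref{thm:FGT} and Lemma~\ref{lem:infty}, both sides equal $p_\infty$. So all the
inequalities are equalities. This proves (b) for $n+1$, and shows that
$\ch B(j)\equiv p_j$ modulo $q^{n+1}$.

\smallskip
\emph{Step 3: freeness.} In $q$-degrees $\le n$ the algebra $B(j)$ now embeds in
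$B(\infty)$, so it is supercommutative there. The map $B(j-1)\to B(j)$ becomes bijective
after inverting $\beta_j$. So over the fraction field of $R$, the generators of $B(j)$ of
$q$-degree $<n$ are part of a system of free generators of $B(\infty)$. In particular they
satisfy no relation in $q$-degree $n$.

Let $Q(j)$ be the quotient of $B(j)_n$ by the products of elements of positive $q$-degree.
To prove (a) for $n+1$ it remains to show that $Q(j)$ is a free $R$-module. By what we have
just seen, $\ch Q(j)$ is determined by the factors $f_n(h)^{\pm1}$ of $p_j$. So
$\ch Q(j)=\ch Q(j-1)$ unless $m_j=n$.

We first show by induction on $j$ that $Q(j)$ is torsion-free. This holds for $j=0$. If it
holds for $j-1$, then $Q(j-1)\to Q(j)$ is injective, because it is bijective after
inverting $\beta_j$. For $m_j\ne n$ this map is therefore bijective. For $m_j=n$ the
products in $B(j-1)_n$ and in $B(j)_n$ are the same, so there is an exact sequence
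\begin{equation}\label{eq:Q}
0\to Q(j-1)\to Q(j)\to R/\beta_j\oplus R/\beta_j\to0.
\end{equation}
The torsion of $Q(j)$ embeds in the last term. If it were nonzero, it would survive
localization at the prime $(\beta_j)$. But each later wall $i$ has either $m_i>n$ or
$\beta_i\neq\pm\beta_j$. So the localization of $Q(j)$ at $(\beta_j)$ equals that of the
free module $Q(\infty)$. Thus $Q(j)$ is torsion-free.

It follows that $Q(j)\subset Q(\infty)$, and that the quotient has a finite filtration by
modules $R/\beta_i$. This quotient has projective dimension at most $1$. Hence the graded
module $Q(j)$ is projective, and so it is free.

\smallskip
\emph{Step 4: the class $\theta$.} Let $m_j=n$. In total degree $1$, the cokernel
in~\eqref{eq:Q} is $R/\beta$, generated in degree $\eps u/t$. So this part of $Q(j)$ has a
homogeneous basis made of elements of $Q(j-1)$ and of the class of one element
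$\vartheta\in B'_n=(F_1)_n$ of degree $\eps u/t$. Then $\beta\vartheta=\theta'z_1$, where
$\theta'\in B$ is a member of a system of free generators and has degree $\eps u$.

The functor $Y$ identifies the map $E_S(b_0,b_{-1})\to E_S(b_1,b_{-1})$ given by $z_1$ with
$F_1\to F_2$. The latter is bijective in $q$-degrees $<2m$. So
$z_0\vartheta=\vartheta'z_1$ for some $\vartheta'\in E_S(b_0,b_{-1})$.
By~\eqref{eq:zprime},
\[
\theta'z_1=\beta\vartheta=z'z_0\vartheta=z'\vartheta'z_1,
\]
and Step 2 gives $\theta'=z'\vartheta'$. The element
$\vartheta'c\in E_S(a,b_{-1})\simeq E_S(ua,b)$ corresponds to an element of $N_0$ of total
degree $2$, so it vanishes. Hence $\theta'c=0$. By~\eqref{eq:N}, the residue of $\theta'$
modulo $\beta$ lies in $R\theta$. It is nonzero and has the same degree as $\theta$, so it
is a nonzero scalar multiple of $\theta$. This proves (c) for $n+1$.
\end{proof}

\section{The strong norm formula}\label{sec:norm}

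\subsection{The Yoneda algebra}
For an algebra $B$ as above, let $B^\circ$ denote its part of total degree zero.

\begin{lemma}\label{lem:step}
Consider a simple wall and a finite-dimensional $\La$-module $V$. Put $X=E_S(b,V)$ and
$X'=E_{S\cup\{\mu'\}}(b,V)$. Suppose that $X$ is torsion-free over $R$ in $q$-degrees $<n$.
Then in $q$-degrees $\le n$ the map $X\to X'$ is injective, $X'=X\cdot(B')^\circ$, and
\[
\ch X'=\frac{1-tu}{1-u}\,\ch X.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:Tres} and Proposition~\ref{prop:wall},
$\ch E_S(b_{-1},V)=\ch E_S(a,V)=t\ch X$. Composition with $z'$ and then with $z_0$ gives
maps $X\to E_S(b_{-1},V)\to X$ whose composite is $\beta$. In $q$-degrees $<n$ the first
map is injective, and hence bijective by dimension. So the second is injective with image
$\beta X$. In these degrees, composition with $i_0$ therefore identifies $X/\beta X$ with
$E_S((a/\beta)[-1],V)$.

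By Theorem~\ref{thm:Iwahori} the map $F_k\to G_k$ is onto for $k\ge1$. So there is
$\zeta_k\in F_k$ of degree $u^k$ with $\zeta_ki_k=i_0$. It follows that in $q$-degrees
$\le n$ the sequences
\[
0\to E_S(b_{k-1},V)\to E_S(b_k,V)\to E_S\bigl(u^k(a/\beta)[-1],V\bigr)\to0
\]
are exact. Their last term is the image of $X\zeta_k$ and has series $u^k(1-t)\ch X$. Now
apply~\eqref{eq:colim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}(1)]
Use the order given by~\eqref{eq:cell}. Choose a chain
$\lambda_-=\lambda_0,\lambda_1,\dots,\lambda_\ell=\lambda$ with
$\lambda_{j}=s_{\alpha_j}\lambda_{j-1}$, where $\alpha_j$ is simple and
$\langle\lambda_j,\alpha_j^\vee\rangle>0$. Let $V=L(\lambda)$, and put
\[
D(j)=E_S(\C_{\lambda_j},\C_{\lambda_j}),\qquad X(j)=E_S(\C_{\lambda_j},V).
\]
Here $S$ is any finite lower set that contains $S_\lambda$ and all predecessors of
$\lambda_j$, but not $\lambda_j$. By Lemma~\ref{lem:indep} the choice does not matter. The
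space $X(j)$ is a $(\calB^\lambda,D(j))$-bimodule. Taking a ball for $S$, we see that each
$D(j)$ is one of the algebras of Theorem~\ref{thm:Iwahori}.

Put $D=D(\ell)$. It lies on a ray with $\mu=\lambda$ and $v=\lambda-\eta$ dominant, and the
walls crossed before it are the pairs $(\beta,m)$ with $\beta\in\Phi_+$ and
$m\le\langle\lambda,\beta^\vee\rangle$. For $j=\ell$ we may also take for $S$ the set of
weights of $V$ other than $\lambda$. Then $V\simeq\C_\lambda$ in the quotient, so
$X(\ell)=D$.

Choose $\eta_j$ near $0$ in the facet $\alpha_j^\perp$ of~\eqref{eq:cell}, such that
$v_j=\lambda_j-\eta_j$ is generic. Then $(\lambda_j,v_j,\alpha_j)$ is a simple wall with
$\mu'=\lambda_{j-1}$. At this wall $D(j)=B'$ and $X(j)=X'$. The functor $T$ identifies
$D(j-1)$ with $B$, and it identifies $X(j-1)$ with $X$ by a map of degree $t^{-1}$. We
obtain injective algebra maps $D(j-1)\to D(j)$ and compatible maps $X(j-1)\to X(j)$. The
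latter are $\calB^\lambda$-linear, because~\eqref{eq:Tres} is an isomorphism of functors.

The positive systems $\Phi_{\lambda_j-\eta}=\Phi_{v_j}$ satisfy
$\Phi_{\lambda_{j-1}-\eta}=s_{\alpha_j}\Phi_{\lambda_j-\eta}$, and the last of them is
$\Phi_+$. The roots $s_{\alpha_\ell}\cdots s_{\alpha_{j+1}}\alpha_j$ run through the
positive roots not orthogonal to $\lambda$. So the monomials $u$ of our $\ell$ walls are
\[
u_\beta=q^{\langle\lambda,\beta^\vee\rangle}t^{\hgt\beta^\vee}\qquad
(\beta\in\Phi_+,\ \langle\lambda,\beta^\vee\rangle>0).
\]

Suppose that all $X(j)$ are torsion-free in $q$-degrees $<n$; this is vacuous for $n=0$. By
Lemma~\ref{lem:step} they all embed in $X(\ell)=D$ in $q$-degree $n$, so they are
torsion-free there too. Hence Lemma~\ref{lem:step} applies in all degrees. Let $Z\subset D$
be the image of $X(0)$. We have shown that $X(0)\to Z$ is bijective, that $Z_0=R$, that
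$Z\supset D(0)^\circ$, and that
\begin{equation}\label{eq:Z}
D=Z\cdot D^\circ,\qquad
\frac{\ch Z}{\ch D}=\prod_\beta\frac{1-u_\beta}{1-tu_\beta}
=\frac{\ch D(0)^\circ}{\ch D^\circ}.
\end{equation}
The last equality comes from~\eqref{eq:pj} at $\eps=0$.

By Lemma~\ref{lem:ind}, $Z$ is a free $\calB^\lambda$-module with a basis in $Z_0=R$, and
this basis has generating function $W_\lambda(t)$. So the algebra map $\calB^\lambda\to D$
is injective, and
\begin{equation}\label{eq:basechange}
Z=\calB^\lambda\otimes_{R'}R,\qquad R'=(\calB^\lambda)_0.
\end{equation}
In particular $Z$ is a subalgebra of $D$. By the first equality in~\eqref{eq:Z}, the odd
generators of $D$ can be chosen in $Z$. So $Z$ contains the tensor product of $D(0)^\circ$
with the exterior algebra on these generators. By the second equality, $Z$ equals this
tensor product. Thus $Z$ is a free supercommutative $R$-algebra.

The polynomial ring $R$ is finite and free over its graded subring $R'$. So $R'$ has finite
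global dimension and is itself a polynomial ring. Lift free generators of
$Z\otimes_R\C=\calB^\lambda\otimes_{R'}\C$ to $\calB^\lambda$. The lifts generate $Z$
freely over $R$. By~\eqref{eq:basechange} and faithful flatness, they generate
$\calB^\lambda$ freely over $R'$.

It remains to compute the series. By~\eqref{eq:pj} and~\eqref{eq:Z},
\[
\ch\calB^\lambda=\frac{p_0}{W_\lambda(t)}
\prod_{m<\langle\lambda,\beta^\vee\rangle}\frac{1-tu}{1-u}
\prod_{m\le\langle\lambda,\beta^\vee\rangle}\frac{1+\eps u/t}{1+\eps u},
\]
where $(\beta,m)\in\Phi_+\times\Z_{>0}$ and $u=q^mt^{\hgt\beta^\vee}$. The $h_i(0)$ are the
exponents of the stabilizer of $\lambda$, so
$(1-t)^rW_\lambda(t)=\prod_i(1-t^{h_i(0)+1})$. Applying~\eqref{eq:telescope} for each $m$
gives
\[
\ch\calB^\lambda=\prod_{k\ge0}\prod_{i=1}^r
\frac{1+\eps q^{k+1}t^{h_i(k)}}{1-q^kt^{h_i(k)+1}}.
\]
This determines the degrees of the generators, and they are as stated.
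\end{proof}

\subsection{Formality}
Write $\calB=\calB^\lambda$. Let $\mathbb B$ be the derived endomorphism algebra of
$L(\lambda)$ in the quotient category, so that $H(\mathbb B)=\calB$.

\begin{proposition}\label{prop:formal}
The bigraded dg algebra $\mathbb B$ is formal.
\end{proposition}

\begin{proof}
The inclusions $\calB\subset D\subset B(\infty)$ are induced by exact functors, namely
restriction and Serre quotients. By Lemma~\ref{lem:infty} their composite lifts to an
$A_\infty$-morphism from $\mathbb B$ to $B(\infty)$ with zero differential.

Let $K$ be obtained from $R$ by inverting all nonzero homogeneous elements, and put
$\widetilde B=B(\infty)\otimes_RK$. The $R$-modules $Z\subset B(\infty)$ have the same rank
in each $q$-degree. So $\widetilde B=\calB\otimes_{R'}K$ by~\eqref{eq:basechange}. The
Jacobian of $R'\subset R$ is invertible in $K$, and therefore
$\Omega^k_{\widetilde B}=\widetilde B\otimes_\calB\Omega^k_\calB$. The modules
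$\Omega^k_\calB$ are free. By the Hochschild--Kostant--Rosenberg theorem, the $k$-th
Hochschild cohomology of $\calB$ or $\widetilde B$ with coefficients in a symmetric
bimodule $M$ is $\Hom(\Omega^k,M)$. Hence in the diagram
\[
HH^\bullet(\calB,\calB)\longrightarrow HH^\bullet(\calB,\widetilde B)\longleftarrow
HH^\bullet(\widetilde B,\widetilde B)
\]
the first map is injective and the second is bijective.

Take a minimal model $(\calB,\mathsf m_2,\mathsf m_3,\dots)$ of $\mathbb B$. It comes with
an $A_\infty$-morphism $(\phi_1,\phi_2,\dots)$ to $\widetilde B$ in which $\phi_1$ is the
inclusion. All cochains are taken normalized and preserve the bigrading. Let $k\ge3$, and
suppose that $\mathsf m_i=0$ for $3\le i<k$ and $\phi_i=0$ for $2\le i<k-1$. Then
$\mathsf m_k$ is a Hochschild cocycle, and the morphism equation in arity $k$ reads
$\phi_1\mathsf m_k=\pm\delta\phi_{k-1}$.

By injectivity of the first map, $\mathsf m_k$ is a coboundary. We remove it by an
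$A_\infty$-isomorphism that agrees with the identity in arities $<k-1$. Now $\phi_{k-1}$ is
a cocycle. Restriction from $\widetilde B$ to $\calB$ is onto both on cochains and on
cohomology, so $\phi_{k-1}$ extends to a Hochschild cocycle of $\widetilde B$. This cocycle
defines a locally nilpotent coderivation of the bar construction of $\widetilde B$ that
commutes with the differential. Composing with the exponential of its negative removes
$\phi_{k-1}$.

This completes the inductive step. The modifications stabilize in each arity, and in the
limit $\mathsf m_k=0$ for all $k\ge3$.
\end{proof}

\subsection{Endomorphisms of the standard complex}

\begin{proof}[End of the proof of Theorem~\ref{thm:norm}]
Let $e=\sum_{\nu\not<\lambda}e_\nu$. For a complex $M$ of $eUe$-modules consider the dg
$\mathbb B$-module $M^\dagger=\RHom_{eUe}(M,eL(\lambda))$. As in the proof of
Theorem~\ref{thm:order}, we have $\REnd(\M(\lambda))=\REnd_{eUe}(e\M(\lambda))$ and
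$(e\M(\lambda))^\dagger\simeq\C$. Consider the natural map
\[
\RHom_{eUe}(e\M(\lambda),M)\longrightarrow\RHom_{\mathbb B}(M^\dagger,\C).
\]
It is a quasi-isomorphism for $M=eL(\lambda)$, and hence for finite extensions of shifts of
$eL(\lambda)$. In a given bidegree, both sides depend only on the quotient of $M$ by its
part of sufficiently high degree $k+l$. So the map is also a quasi-isomorphism for
$M=e\M(\lambda)$. With Proposition~\ref{prop:formal} this gives
\[
\REnd(\M(\lambda))^{op}\simeq\REnd_{\mathbb B}(\C)\simeq\REnd_{\calB}(\C).
\]
Since $\calB$ is free supercommutative, the Koszul resolution identifies the right-hand
side with a free supercommutative algebra with zero differential. A generator of $\calB$ of
degree $\eps^dq^kt^l$ contributes a generator in $H^\bullet(\M(\lambda))^\lambda$ of
bidegree $(k,l)$ and total degree $1-d$. Its ordinary cohomological degree is $1-d-l$. This
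equals $-h$ for both generators in part (1).
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}
Let $\g=\mathfrak{sl}_2$ and $\lambda=n\omega$. The exponent is $0$ for $k<n$ and $1$ for
$k\ge n$. So $\calA^\lambda$ has $2n$ generators in $H^0$, and all the others lie in
$H^{-1}$. The corollary reads
\[
\langle P_\lambda,P_\lambda\rangle=
\frac{(q;q)_n}{(t;q)_n}\cdot\frac{(q^{n+1}t;q)_\infty}{(q^nt^2;q)_\infty}.
\]
\end{example}

\begin{example}
In general, the number of vanishing exponents of $I_k$ is the number of simple roots
$\alpha$ with $\langle\lambda,\alpha^\vee\rangle>k$. So the part of $\calA^\lambda$ of
$\xi$-degree zero is a polynomial ring with generators of $x$-degrees
$1,\dots,\langle\lambda,\alpha^\vee\rangle$ for each simple root $\alpha$. This agrees with
the known endomorphism ring of the global Weyl module of $\g\otimes\C[x]$.

For large $k$ the exponents of $I_k$ are those of $\g$, and they are positive. Hence
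$\calA^\lambda$ has polynomial generators in negative cohomological degrees. It follows
that for $\g\ne0$ no standard complex $\M(\lambda)$ has bounded cohomology.
\end{example}

\begin{thebibliography}{99}

\bibitem{ABCHT} T.~Abe, M.~Barakat, M.~Cuntz, T.~Hoge, H.~Terao,
\emph{The freeness of ideal subarrangements of Weyl arrangements},
J. Eur. Math. Soc. 18 (2016), 1339--1348.

\bibitem{AL} R.~Anno, T.~Logvinenko, \emph{Spherical DG-functors},
J. Eur. Math. Soc. 19 (2017), 2577--2656.

\bibitem{Be} R.~Bezrukavnikov,
\emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone},
Represent. Theory 7 (2003), 1--18.

\bibitem{CI} V.~Chari, B.~Ion, \emph{BGG reciprocity for current algebras},
Compos. Math. 151 (2015), 1265--1287.

\bibitem{Ch1} I.~Cherednik,
\emph{Double affine Hecke algebras and Macdonald's conjectures},
Ann. of Math. 141 (1995), 191--216.

\bibitem{Ch2} I.~Cherednik, \emph{Intertwining operators of double affine Hecke algebras},
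Selecta Math. 3 (1997), 459--495.

\bibitem{FGT} S.~Fishel, I.~Grojnowski, C.~Teleman,
\emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian},
Ann. of Math. 168 (2008), 175--220; arXiv:math/0411355.

\bibitem{HLS} D.~Halpern-Leistner, S.~Sam,
\emph{Combinatorial constructions of derived equivalences},
J. Amer. Math. Soc. 33 (2020), 735--773.

\bibitem{KKM} S.~Kato, A.~Khoroshkin, I.~Makedonskyi,
\emph{Categorification of DAHA and Macdonald polynomials}, arXiv:2103.10009.

\bibitem{Kh} A.~Khoroshkin, \emph{Highest weight categories and Macdonald polynomials},
arXiv:1312.7053.

\bibitem{Ma} M.~Manetti, \emph{On some formality criteria for DG-Lie algebras},
J. Algebra 438 (2015), 90--118.

\bibitem{Mi} J.~Miyachi,
\emph{Localization of triangulated categories and derived categories},
J. Algebra 141 (1991), 463--483.

\bibitem{Sl} W.~Slofstra, \emph{Twisted strong Macdonald theorems and adjoint orbits},
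arXiv:1105.2971.

\bibitem{ST} E.~Sommers, J.~Tymoczko, \emph{Exponents for $B$-stable ideals},
Trans. Amer. Math. Soc. 358 (2006), 3493--3509; arXiv:math/0406047.

\end{thebibliography}
\end{document}
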